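# Fourier duality for isomonodromic tau functions and wild character varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** The p–q duality of two-dimensional gravity is known to be a Fourier transform at the level of formal connections. We prove the corresponding duality of partition functions for irreducible meromorphic connections on $\mathbb P^1$ with arbitrary rank, poles, ramification and multiplicities. The isomonodromic tau functions of a connection and of its Fourier transform differ by an explicit product of local factors. We also prove that the Fourier transform is a symplectic isomorphism of stable wild character varieties, for all formal types. This follows from a formula expressing the Atiyah–Bott form as the trace of $d\partial\wedge dx$ on a module over the Weyl algebra.

## 1. Introduction

The partition function of the $(p,q)$ model of 2D gravity is given by the tau function of a rank $p$ connection with one ramified pole. Luu [L] and Luu–Schwarz [LS] showed that the local Fourier transform exchanges the formal types, and hence the times, of the $(p,q)$ and $(q,p)$ models. Formal types do not determine tau functions, which depend transcendentally on Stokes data. This paper determines what the Fourier transform does to the tau function and to the symplectic structure on the space of Stokes data.

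**Known results on tau functions.** Fukuma–Kawai–Nakayama [FKN] established p–q duality of Green's functions for the scalar string equation; see also [KM]. Harnad [H] found the duality for Fuchsian systems with a constant term. Boalch [B2] extended it to simply-laced systems, which have one unramified pole of order at most three and otherwise simple poles. Yamakawa [Y] compared the isomonodromy equations for a wider class of unramified connections. Alameddine–Marchal [AM] compared the tau functions of one dual pair, of ranks three and two. I know of no previous formula for general connections.

**Known results on moduli spaces.** The stationary phase formula gives the formal type of the Fourier transform [Ma, BE, Sa, Ar], and Bloch–Esnault [BE] showed that the index of rigidity is preserved. The transformed Stokes data are described in [Ma, Mo]. Symplectic isomorphisms are known in the simply-laced case [B2, B4] and in the setting of Szabó's Plancherel theorem [Sz]. Douçot–Hohl [DH1] computed the transform for a class of ramified connections. They conjectured that it respects the quasi-Hamiltonian structures, and checked in examples that it is symplectic. The relation with symplectic structures is still listed as a question in [DH2].

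**New results.** Theorem A is the product formula $\tau=\hat\tau\prod_\alpha\varepsilon_\alpha$, with closed formulas for the local factors. Theorems B and C show that the Fourier transform is symplectic, on the de Rham and the Betti side respectively. In particular, Theorem C proves the symplectic statement predicted by the Douçot–Hohl conjecture, on stable loci and with no restriction on singularities.

I do not treat the finer quasi-Hamiltonian statement for framed spaces. As usual, tau functions are defined only up to a factor that is constant along the deformation.

The proofs use Tate's traces [T], the Grassmannian description of tau functions [SW], and Arinkin's view of the local Fourier transform as a second module structure on one topological vector space [Ar].

## 2. Definitions and statements

### 2.1 The Fourier transform

Let $k\supset\mathbb C$ be an algebraically closed field and let $D=k\langle x,y\rangle/(yx-xy-1)$. A *connection* is a finite-dimensional $k(x)$-space $V$ on which $y$ acts as a covariant derivative. A system $\Psi_x=A\Psi$ corresponds to row vectors with $yv=v_x+vA$.

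Throughout, $V$ is irreducible and is not the rank one connection $\partial_x+b$ with $b\in k$. It contains a unique simple $D$-submodule $M$, its minimal extension, and $V/M$ is $k[x]$-torsion. By our assumption $M$ has no $k[y]$-torsion. The *Fourier transform* of $V$ is
$$\hat V=k(y)\otimes_{k[y]}M,\qquad(\hat x,\hat y)=(y,-x).$$
It satisfies the same assumptions, and its minimal extension is again $M$.

### 2.2 Branches

For $a\in\mathbb P^1$, let $O_a\subset K_a$ be the completed local ring and its fraction field. By the Levelt–Turrittin theorem, $V_a=K_a\otimes V$ is a direct sum of *branches* $V_\alpha=W((z))$, with $W$ finite-dimensional, on which
$$\xi=z^m,\qquad \eta=\frac1{mz^m}\Big(z\partial_z+zT'(z)+\Theta+\frac{1-m}2\Big).\tag{1}$$
The notation is as follows.

- Each branch has a *centre* $(a,b)\in\mathbb P^1\times\mathbb P^1$. We put $\xi=x-a$ and $\eta=y-b$, where $x-\infty$ means $x$ and $y-\infty$ means $y$.
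- Either $T=\sum_{j=1}^st_jz^{-j}$ with $t_s\ne0$, and the branch is *wild*, or $T=0$ and $s=0$, and it is *tame*. Also $\Theta\in\operatorname{End}W$.
- The integers $m$ and $n:=-m-s$ are nonzero. The point $a$ is finite iff $m>0$, and $b$ is finite iff $n>0$.
- The exponential factor is $T$ if $b=\infty$, and $bx+T$ otherwise. Its ramification index is exactly $|m|$, so tame branches have $m=-n=\pm1$. Distinct branches at $a$ have factors that are not Galois conjugate.

Thus $\eta$ is a Kac–Schwarz operator. The eigenvalues of $\Theta$ can be shifted by integers. A *normalisation* is a choice of them such that no two in one branch differ by a nonzero integer, and none in a tame branch is a nonzero integer. Every $V$ has one. Put
$$L_\alpha=W[[z]],\qquad H_\alpha=z^{-1}W[z^{-1}].$$
The $L_\alpha$ define a vector bundle $\mathcal E$ on $\mathbb P^1$ with generic fibre $V$.

Let $S\ni\infty$ be a finite set containing the singular points, and let $V(U)$ be the space of sections of $\mathcal E$ on $U=\mathbb P^1\setminus S$. Let $\mathbb V$, $L$, $H$ be the sums of the $V_\alpha$, $L_\alpha$, $H_\alpha$ over the branches at points of $S$. The complex $V(U)\to\mathbb V/L$ computes the cohomology of $\mathcal E$.

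### 2.3 Tau functions

A derivation $\delta$ of $k$ is *isomonodromic* if it lifts to an additive map $\nabla:V\to V$ that commutes with $x$ and $y$ and satisfies $\nabla(\lambda v)=\delta(\lambda)v+\lambda\nabla v$ for $\lambda\in k$. For an isomonodromic family over a polydisc, take $k$ to be the algebraic closure of the field of meromorphic functions. The Lax equations then give lifts of the coordinate derivations.

As usual, the tau function is defined when $V$ is a system on the trivial bundle. Here this means that $\mathcal E(\infty)$ is trivial, or equivalently $\mathbb V=V(U)\oplus L$. Let $\pi$ and $\pi_H$ be the projections along $L$ onto $V(U)$ and $H$. Define
$$\delta\log\tau=-\operatorname{Tr}\big((\pi-\pi_H)\nabla|_L\big).\tag{2}$$
The operator in (2) is a $k$-linear endomorphism of $L$ of finite rank. In §3 we check that (2) is a closed one-form, and that it is the form of Jimbo–Miwa–Ueno [JMU] in their setting.

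For a wild branch, let $R=k[\Theta]\subset\operatorname{End}W$, and define elements of $R((z))$ by
$$X=z^m,\qquad Y=\frac{zT'+\Theta}{mz^m},\qquad w=Y^{1/n}=cz+\cdots,\qquad c^n=-\frac{st_s}m .$$
Since $\operatorname{Res}Y\,dX=\Theta$, there is a unique decomposition
$$-X\,dY=d\hat T+\Theta\frac{dw}w+d\phi,\qquad \hat T\in w^{-1}k[w^{-1}],\quad\phi\in wR[[w]].\tag{3}$$
The Legendre transform $\hat T$ has degree $s$. It is independent of $\Theta$, because $\Theta$ enters $Y$ only at relative order $z^s$. Define the *local factor* $\varepsilon_\alpha$ by
$$\log\varepsilon_\alpha=\frac12\operatorname{tr}\operatorname{Res}\Big(\hat T\,d\phi-\Theta\,(T-XY)\frac{dw}w\Big)+\Big(\frac{\operatorname{tr}\Theta^2}2+\frac{(mn-1)\dim W}{24}\Big)\log c.\tag{4}$$
Here $\operatorname{tr}$ is the trace on $W$, and residues are taken at $z=0$.

**Theorem A.** *A normalisation of $V$ determines a normalisation of $\hat V$ with the following properties.*

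1. *$H^i(\mathbb P^1,\mathcal E)\cong H^i(\mathbb P^1,\hat{\mathcal E})$ for $i=0,1$. In particular, $\tau$ is defined iff $\hat\tau$ is.*
2. *A derivation is isomonodromic for $V$ iff it is isomonodromic for $\hat V$.*
3. *When the tau functions are defined,*
$$\tau=\hat\tau\prod_{\alpha\ \mathrm{wild}}\varepsilon_\alpha,$$
*in the sense that the logarithmic derivatives agree for every isomonodromic $\delta$.*

Part 2 is formal in the language of $D$-modules. The main assertion is part 3.

### 2.4 Symplectic forms

Let $\mathcal T_V$ be the space of self-extensions of $V$ that split over every $K_a$. It is the tangent space to the moduli space with fixed formal types. A class is represented by a first-order deformation $\dot A\in\operatorname{End}_{k(x)}V$ of $y$ such that $\dot A=[y,g_a]$ with $g_a\in\operatorname{End}_{K_a}V_a$, for each $a$. The Atiyah–Bott form is
$$\Omega(\dot A,\dot A')=\sum_a\operatorname{Res}_a\operatorname{tr}(g_a\dot A')\,dx .$$

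A self-extension of $M$ is a first-order deformation of the string equation $[y,x]=1$. It is given by $\dot x,\dot y\in\operatorname{End}_kM$ with $[\dot y,x]+[y,\dot x]=0$, modulo coboundaries $([x,h],[y,h])$. Let $\mathcal T_M$ be the space of classes that have a representative with $\dot x,\dot y$ of finite rank.

**Theorem B.** *Localisation is an isomorphism $\mathcal T_M\to\mathcal T_V$, under which*
$$\Omega=\operatorname{Tr}_M(\dot y\,\dot x'-\dot x\,\dot y').\tag{5}$$
*Consequently the Fourier transform induces a symplectic isomorphism $\mathcal T_V\cong\mathcal T_{\hat V}$.*

Now take $k=\mathbb C$. Let $\mathcal M$ be the set of isomorphism classes of irreducible connections formally isomorphic to $V$ at every point. The Riemann–Hilbert–Birkhoff correspondence identifies it with the stable locus of a wild character variety. This carries a symplectic form obtained by quasi-Hamiltonian reduction [B3, BY]. Define $\hat{\mathcal M}$ in the same way from $\hat V$.

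**Theorem C.** *The Fourier transform is a holomorphic symplectic isomorphism $\mathcal M\to\hat{\mathcal M}$.*

Möbius transformations and rank one twists visibly preserve $\Omega$. So their composites with Fourier transforms are symplectic too. These include middle convolution and the operations that realise the Argyres–Douglas dualities in [Do].

## 3. Traces and the tau form

Consider a finite sum of spaces $W((z))$ with the $z$-adic topology. A *lattice* is a subspace that contains $\bigoplus z^jW[[z]]$ with finite codimension, for some $j$. A subset is *bounded* if it lies in a lattice. An operator has *order* $\ge j$ if it raises valuations by at least $j$.

An operator is of *trace class* if it kills a lattice and has bounded image. These operators form a two-sided ideal in the continuous operators. They have a trace, and $\operatorname{Tr}AB=\operatorname{Tr}BA$ if $A$ is of trace class [T]. A trace class operator of positive order has trace zero. If $K\in\operatorname{End}W[[z,\zeta]][1/z\zeta]$, the operator $f\mapsto\operatorname{Res}_\zeta K(z,\zeta)f(\zeta)d\zeta$ with integral kernel $K$ has trace $\operatorname{tr}\operatorname{Res}K(z,z)dz$.

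For a projection $\pi$ along a lattice and continuous operators $A,B$, put
$$c_\pi(A,B)=\operatorname{Tr}([\pi,A]B)=\operatorname{Tr}((1-\pi)B\pi A)-\operatorname{Tr}((1-\pi)A\pi B).$$
This is antisymmetric. Two such projections differ by a trace class operator, so
$$c_{\pi'}(A,B)-c_\pi(A,B)=\operatorname{Tr}\big((\pi'-\pi)[A,B]\big).\tag{6}$$

Write $c_H$ for $c_{\pi_H}$. The integral kernel of $\pi_H$ is $1/(z-\zeta)$, expanded in powers of $\zeta$. For a scalar series $f$, the commutator $[\pi_H,f]$ therefore has kernel $-(f(z)-f(\zeta))/(z-\zeta)$. This gives Tate's formula
$$c_H(f,g)=-\operatorname{tr}\operatorname{Res}g\,df\qquad(g\in\operatorname{End}W((z))).\tag{7}$$

**Lemma 1.** *On a wild branch,*
$$c_H(\xi^2,\eta^2)=-\kappa_m,\qquad\text{where }\ \kappa_m=\frac{2\operatorname{tr}\Theta^2}m+\frac{(m^2-1)\dim W}{6m}.$$
*Moreover $c_H(\xi^2,\eta)=0$ if $m<0$, and $c_H(\xi,\eta^2)=0$ if $m>0$.*

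*Proof.* We have $\eta=X_z^{1/2}(\partial_X+Y)X_z^{-1/2}$. Put $h=X(z)-X(\zeta)$. Then
$$\frac{(X_z(z)X_z(\zeta))^{-1/2}}{z-\zeta}=\frac{1+\lambda h^2+O(h^3)}h,\qquad\lambda=\frac{\{z,X\}}{12}=\frac{m^2-1}{24m^2X^2},$$
where $\{z,X\}$ is the Schwarzian derivative. Hence $X_z^{-1/2}[\pi_H,f]X_z^{1/2}$ has kernel
$$-\Big(f_X+\tfrac12f_{XX}h+(\tfrac16f_{XXX}+\lambda f_X)h^2+\cdots\Big)$$
with respect to $dX(\zeta)$, the coefficients being evaluated at $\zeta$. Apply $\partial_X+Y$ once or twice, set $h=0$, and discard exact forms. We obtain
$$c_H(f,\eta)=-\operatorname{tr}\operatorname{Res}Y\,df,\qquad c_H(f,\eta^2)=-\operatorname{tr}\operatorname{Res}(Y^2+2\lambda)\,df.$$
All three claims follow, because $XY$ is a polynomial in $z^{-1}$ with constant term $\Theta/m$. ∎

**Lemma 2.** *The spaces $L_\alpha$ and $H_\alpha$ depend only on the normalisation. Suppose $\delta$ is isomonodromic, and let it act coefficientwise on $W((z))$ in a Jordan basis for $\Theta$. Then $\delta\Theta=0$, and $\nabla$ acts on each branch as $\delta+B$, where*
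$$B=\delta T+(\delta b)\xi-(\delta a)\eta+C,\qquad C\in\operatorname{End}W,\tag{8}$$
*with the convention $\delta\infty=0$. In particular $B$ preserves $H$.*

*Proof.* The connection $\operatorname{End}V_a$ is the direct sum of $\bigoplus_\alpha\operatorname{End}W((z))$ and a purely irregular connection. On the second summand, $\operatorname{ad}y$ is injective. On the first, $m\xi\operatorname{ad}y=z\partial_z+\operatorname{ad}\Theta$, which is invertible in every nonzero degree. The same holds for maps between two presentations (1) with the same normalisation, once their coordinates are matched by roots of unity. So isomorphisms between such presentations are block diagonal and constant. This proves the first claim.

Start with any bases of the spaces $W$. The operator $\nabla'=\delta+\delta T+(\delta b)\xi-(\delta a)\eta$ commutes with $x$, and $[\nabla',y]=\delta\Theta/m\xi$. So $C=\nabla-\nabla'$ is $K_a$-linear and $[y,C]=\delta\Theta/m\xi$. By the first paragraph, $C$ is block diagonal and constant, and $\delta\Theta=[\Theta,C]$. Thus $\delta$ kills the eigenvalues of $\Theta$, and $\delta\Theta=0$ in a Jordan basis. ∎

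Put $P=\pi-\pi_H$. It kills $L$ and has image in $L$. So $\operatorname{Tr}(PA)=0$ whenever $A$ preserves $L$, and (2) reads $\delta\log\tau=-\operatorname{Tr}(PB)$. By irreducibility, $\nabla$ is unique up to adding a scalar, so (2) does not depend on the lift.

**Closedness.** Since $\delta$ preserves $L$ and $\nabla$ preserves $V(U)$, we have $[\delta,P]=-(1-\pi)B\pi$. For commuting derivations $\delta_1,\delta_2$, the curvature $\delta_1B_2-\delta_2B_1+[B_1,B_2]$ is an endomorphism of the connection $V$, hence a scalar. Using (6),
$$\delta_1\operatorname{Tr}(PB_2)-\delta_2\operatorname{Tr}(PB_1)=c_\pi(B_1,B_2)-\operatorname{Tr}(P[B_1,B_2])=c_H(B_1,B_2).$$
This vanishes because $B_1$ and $B_2$ preserve $H$.

**Comparison with [JMU].** In that setting there is a formal solution $G(z)e^{\Xi}$ at each pole, with $G$ an invertible power series and $\Xi$ diagonal. The presentation (1) is $v\mapsto vG$ at finite poles and $v\mapsto xvG$ at $\infty$. The diagonal block of $P$ at a pole has kernel $(G(\zeta)^{-1}G(z)-1)/(z-\zeta)$, acting on row vectors. Up to an operator preserving $L$, the operator $B$ is the variation $\delta\Xi$ at fixed $x$. So (2) equals $-\sum_a\operatorname{Res}_a\operatorname{tr}(G^{-1}dG\,\delta\Xi)$, which is the Jimbo–Miwa–Ueno form.

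## 4. A Fourier-invariant completion of $M$

For finite $a$, the module $M_a=O_a\otimes M\subset V_a$ has no nonzero torsion quotient. It is therefore generated over $O_a\langle y\rangle$ by any sufficiently small lattice. By (1), it is the sum of the wild branches at $a$ and the subspace
$$W[[z]]\oplus z^{-1}(\Theta W)[z^{-1}]$$
of the tame branch. The $O_a$-span of $\ker y$ in $V_a$ is the submodule $N_a=(\ker\Theta)[[z]]$ of the tame branch. Define
$$\mathbb V'=V_\infty\oplus\bigoplus_{a\in S\setminus\infty}M_a,\qquad N=\bigoplus_{a\in S\setminus\infty}N_a,\qquad\mathbb M=\mathbb V'/N=\bigoplus_\alpha\mathbb M_\alpha .$$
Decomposing the torsion module $V(U)/M$ by support gives
$$V(U)\cap\mathbb V'=M,\qquad V(U)+\mathbb V'=\mathbb V.\tag{9}$$
The module $M$ embeds diagonally in $\mathbb M$. We have $N\subset L\subset\mathbb V'$, and we write $L$ and $H$ also for the images of $L$ and $H\cap\mathbb V'$ in $\mathbb M$.

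We have $\mathbb M_\alpha=V_\alpha$, except for tame branches at finite points. There, $\mathbb M_\alpha$ has graded pieces $W/\ker\Theta\cong\Theta W$, and $\eta$ is bijective of degree $-1$. So on every $\mathbb M_\alpha$ the following holds.

$(*)$ If $a$ is finite, $\xi$ has positive order. If $a=\infty$, it has an inverse of positive order. The same is true of $b$ and $\eta$.

Let $\hat{\mathbb M}$ be the same construction for $\hat V$. We regard it as a $D$-module through $(x,y)=(-\hat y,\hat x)$, and record centres in the coordinates $(x,y)$. It also satisfies $(*)$. The next proposition is a form of the stationary phase principle that keeps track of $M$.

**Proposition 3.** *There is a topological $D$-isomorphism $\mathbb M\cong\hat{\mathbb M}$ that is the identity on $M$. A continuous $D$-endomorphism of $\mathbb M$ that vanishes on $M$ is zero.*

*Proof.* Let $h$ be a continuous $k[x]$-linear map from a summand over $a$ to a summand over $a'\neq a$. If $a$ is finite, then $h(v)=(x-a)^{-j}h((x-a)^jv)\to0$ by $(*)$. If $a=\infty$, then $h(v)=(x-a')^jh((x-a')^{-j}v)\to0$. So $h=0$.

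A continuous endomorphism of $\mathbb M$ therefore preserves $V_\infty$ and each $M_a/N_a$. By continuity it is linear over $K_\infty$ and $O_a$ respectively. The image of $M$ generates each of these modules, which proves the second claim.

Let $\hat{\mathbb M}^a$ be the sum of the summands of $\hat{\mathbb M}$ whose centre has $x$-coordinate $a$. By $(*)$ it is a module over $O_a$, or over $K_\infty$ if $a=\infty$. So $M\to\hat{\mathbb M}^a$ extends to a continuous $D$-linear map on $M_a$, or on $V_\infty$. For finite $a$ this map kills $N_a$, because $y$ is invertible on $\hat{\mathbb M}^a$. We obtain a map $\mathbb M\to\hat{\mathbb M}$ that is the identity on $M$. By symmetry there is one in the other direction. They are mutually inverse by the second claim and its counterpart for $\hat{\mathbb M}$. ∎

On wild branches we need an explicit isomorphism with an error estimate. Give $W((w))$ the $D$-module structure
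$$\eta=w^n,\qquad-\xi=\frac1{nw^n}\Big(w\partial_w+w\hat T'(w)+\Theta+\frac{1-n}2\Big).\tag{10}$$
This is (1) for $(\hat\xi,\hat\eta)=(\eta,-\xi)$, with $m$ and $n$ exchanged.

**Proposition 4.** *For a wild branch there is a topological $D$-isomorphism $\mathcal U:W((w))\to W((z))$ of the form $\mathcal U=\mathcal U_0(1+\rho)$, where $\rho$ has order $\ge s$ and*
$$\mathcal U_0g=(dw/dz)^{1/2}e^{-\phi}g(w(z)).$$

*Proof.* We use a formal Gaussian integral. We work over $R$, adjoin $z^{1/2}$, and tensor with $W$ at the end. Put $\sigma=dY/dX$, which has valuation $n-m$. Give a new variable $u$ the valuation $(n-m)/2$, and consider power series in $u$ whose terms tend to zero. Define an average by $\langle u^{2j}\rangle=(2j-1)!!\,\sigma^j$ and $\langle u^{2j+1}\rangle=0$. Set
$$\Phi=\sum_{j\ge2}\frac{u^j}{j!}\,\partial_Y^{j-1}X=\frac{u^2}{2\sigma}+\Phi_3,\qquad J[G]=\sigma^{1/2}\langle e^{-\Phi_3}G\rangle,\qquad I(g)=J[e^{u\partial_Y}g].$$

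The operator $u\partial_Y$ has order $\ge s/2$, and the $j$-th term of $\Phi$ has valuation $\ge(j-2)s/2$. So these series converge. The terms $u\partial_Y$ and $u^3\partial_Y^2X$ are odd in $u$ and average to zero. Hence $I=\sigma^{1/2}(1+\text{order}\ge s)$.

The Gaussian moments give the usual rules for integration by parts and differentiation under the integral:
$$J[\partial_uG-G\,\partial_u\Phi]=0,\qquad\partial_YJ[G]=J[\partial_YG-G\,\partial_Y\Phi].$$
Here $\partial_u\Phi=e^{u\partial_Y}X-X$ and $\partial_Y\Phi=\partial_u\Phi-u/\sigma$. Take $G=e^{u\partial_Y}g$, so that $\partial_uG=\partial_YG$. The first rule gives
$$I\circ(X-\partial_Y)=X\circ I.$$
Subtracting the first rule from the second gives $\partial_XI(g)=J[uG]=I(Yg)-YI(g)$, that is,
$$I\circ Y=(\partial_X+Y)\circ I.$$

By (3), the operator $\xi$ in (10) equals $Y_w^{1/2}e^{\phi}(X-\partial_Y)e^{-\phi}Y_w^{-1/2}$. So $\mathcal U=X_z^{1/2}\,I\,e^{-\phi}Y_w^{-1/2}$ intertwines (10) and (1). It has the stated form because $X_z\sigma/Y_w=dw/dz$. ∎

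**Proposition 5.** *There is a normalisation of $\hat V$ for which $\hat L=L$ in $\mathbb M$. The decompositions into branches agree. On tame summands $\hat H=H$, and on wild summands $\hat H=\mathcal U(w^{-1}W[w^{-1}])$.*

*Proof.* Put $E=\xi\eta$ if $a$ is finite, and $E=-\eta\xi$ if $a=\infty$. On a tame summand, $E=z\partial_z+\Theta$, so each graded piece is killed by a nonzero polynomial in $E$. On a wild summand, every nonzero polynomial in $E$ is bijective. So there are no nonzero continuous $D$-maps between tame and wild summands with the same centre. The isomorphism of Proposition 3 therefore respects centres and matches tame parts with tame parts and wild parts with wild parts.

On a tame summand, the definition of $E$ is unchanged when we pass to $(\hat\xi,\hat\eta)=(\eta,-\xi)$. Choose the same non-integer eigenvalues on both sides. Each graded piece is then the same sum of generalised eigenspaces of $E$ on both sides. Hence $\hat L=L$ and $\hat H=H$ there.

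By Proposition 4, the wild part of $\hat{\mathbb M}$ is the sum of the modules (10). Their exponential factors have exact ramification $|n|$ and are pairwise non-conjugate. Indeed, take $W=k$ and $\Theta=0$ in Proposition 4. A failure would give a non-scalar endomorphism of an irreducible formal connection in $x$, or an isomorphism between two with non-conjugate factors. So (10) is a normalised presentation of the wild branches of $\hat V$. Finally, $\mathcal U(W[[w]])=W[[z]]$. ∎

## 5. Proof of Theorem A

### 5.1 Reduction to one branch

By (9), the complex $V(U)\to\mathbb V/L$ is quasi-isomorphic to $M\to\mathbb M/L$. By Propositions 3 and 5, the latter complex is the same for $V$ and $\hat V$. This proves part 1.

Let $\nabla$ lift $\delta$ to $V$. The module $(M+\nabla M)/M$ is a torsion quotient of $M$, hence zero. So $\nabla$ preserves $M$, and it extends to a lift $\hat\nabla$ on $\hat V$. By symmetry this proves part 2.

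Both lifts act continuously on $\mathbb M$. Their difference is $D$-linear and vanishes on $M$, so it is zero by Proposition 3.

The operators $\pi$, $\pi_H$ and $\nabla$ preserve $\mathbb V'$ and $N$, and both projections kill $N$. So (2) can be computed in $\mathbb M$, where $\pi$ becomes the projection onto $M$ along $L$. This projection is the same for $\hat V$, and it cancels in the difference:
$$\delta\log\tau-\delta\log\hat\tau=-\sum_{\alpha\ \mathrm{wild}}\ell_\alpha(B),\qquad\ell_\alpha(A):=\operatorname{Tr}_{V_\alpha}\big((\pi_{\hat H}-\pi_H)A\big).\tag{11}$$
Fix a wild branch and write $\ell=\ell_\alpha$. It remains to show that $-\ell(B)=\delta\log\varepsilon_\alpha$.

### 5.2 The local computation

**Step 1: only $\delta T$ contributes.** The functional $\ell$ vanishes on operators that preserve $L$, and in particular on $C$. By (6),
$$\ell([A,A'])=c_{\hat H}(A,A')-c_H(A,A').$$
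Lemma 1 applies to $c_{\hat H}$ through (10). If $b$ is finite, then $m<0<n$, and the lemma gives $-2\ell(\xi)=\ell([\xi^2,\eta])=0$. If $a$ is finite, then $n<0<m$, and it gives $-2\ell(\eta)=\ell([\xi,\eta^2])=0$. So $\ell(B)=\ell(\delta T)$ by (8).

Since $[\xi^2,\eta^2]=-4\xi\eta-2$, the lemma also gives
$$\ell(zT'/m)=\ell(\xi\eta)=-\tfrac14(\kappa_m+\kappa_n).\tag{12}$$

**Step 2: poles of order less than $s$.** Let $\pi_0$ be the projection along $L$ onto $\mathcal U_0(w^{-1}W[w^{-1}])$. By Proposition 4, $\pi_{\hat H}-\pi_0$ has order $\ge s$. Its product with any $f\in z^{1-s}k[[z]]$ therefore has trace zero. Viewing $w$ and $\phi$ as series in $z$, the operator $\pi_0-\pi_H$ has kernel
$$\frac{e^{\phi(\zeta)-\phi(z)}\,(w_z(z)w_z(\zeta))^{1/2}}{w(z)-w(\zeta)}-\frac1{z-\zeta}\in R[[z,\zeta]].$$
Its value on the diagonal is $-\phi_z$. Hence the functional
$$\ell_1(f):=\ell(f)+\operatorname{tr}\operatorname{Res}f\,d\phi$$
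vanishes on $z^{1-s}k[[z]]$.

**Step 3: the leading pole.** By (3), $-nXY=w\hat T'+\Theta+w\phi_w$. Squaring gives
$$\operatorname{Res}(XY)^2\frac{dY}Y=\frac{\Theta^2}n-2\operatorname{Res}XY\,d\phi.$$
Since $XY\,d(XY)$ is exact, the left side equals $-\operatorname{Res}(XY)^2dX/X=-\Theta^2/m$. Thus
$$\operatorname{Res}\frac{zT'}m\,d\phi=\operatorname{Res}XY\,d\phi=\frac{\Theta^2}2\Big(\frac1m+\frac1n\Big).$$
Adding the trace of this to (12), and using $m+n=-s$, we get
$$\ell_1(zT'/m)=\frac{s(mn-1)\dim W}{24mn}.$$
The coefficient of $z^{-s}$ is $c^n$ in $zT'/m$, and it is $-\frac{mn}s\,c^n\,\delta c/c$ in $\delta T$. Step 2 now gives
$$-\ell(B)=\operatorname{tr}\operatorname{Res}\delta T\,d\phi+\frac{(mn-1)\dim W}{24}\,\frac{\delta c}c.\tag{13}$$

**Step 4: integration.** Since $Y\,dX=dT+\Theta\,dz/z$, integrating (3) gives
$$T-XY=\hat T+\phi+\Theta\log\frac w{cz}+\mu,\qquad\mu=\operatorname{Res}(T-XY)\frac{dw}w\in R.$$
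Let $\hat\delta$ be $\delta$ applied coefficientwise in $w$. Then $\hat\delta=\delta+v\partial_z$ with $v=\hat\delta z$, and $\hat\delta Y=0$. Apply $\hat\delta$ to the last identity. The term $-\Theta v/z$ appears on both sides and cancels, leaving
$$\delta T=\hat\delta\hat T+\hat\delta\phi+\delta\mu-\Theta\,\delta c/c.\tag{14}$$
In particular, $\operatorname{Res}\delta T\,d\phi=\operatorname{Res}\hat\delta\hat T\,d\phi$.

The form $X\,dY=d(XY)-Y\,dX$ lies in $R[z^{-1}]\,dz/z$, so $\operatorname{Res}\delta T\cdot X\,dY=0$. Substituting (3) and (14) into this equation gives
$$\operatorname{Res}\hat\delta\hat T\,d\phi+\operatorname{Res}\hat\delta\phi\,d\hat T+\Theta\,\delta\mu-\Theta^2\,\delta c/c=0.$$
On the other hand,
$$\delta\operatorname{Res}\hat T\,d\phi=\operatorname{Res}\hat\delta\hat T\,d\phi-\operatorname{Res}\hat\delta\phi\,d\hat T.$$
Combining the two,
$$2\operatorname{Res}\delta T\,d\phi=\delta\big(\operatorname{Res}\hat T\,d\phi-\Theta\mu\big)+\Theta^2\,\delta c/c.$$
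With (13) and (4), this says that $-\ell(B)=\delta\log\varepsilon_\alpha$. Theorem A is proved. ∎

## 6. Proof of Theorem B

**The pairing is well defined.** Let $(\dot x,\dot y)$ be a finite rank cocycle on any $D$-module, and let $h$ be any $k$-linear endomorphism. Then
$$\operatorname{Tr}(\dot y[x,h]-\dot x[y,h])=\operatorname{Tr}\big(([\dot y,x]+[y,\dot x])h\big)=0.\tag{15}$$
So the right side of (5) depends only on the two classes.

**Localisation is injective.** A self-extension of $M$ has no nonzero torsion submodule or quotient. It is therefore the minimal extension of its localisation, and it splits if its localisation does.

**Finite rank classes split formally.** Let $(\dot x,\dot y)$ have finite rank. For each $a$, it suffices to find a $k$-linear map $\gamma:M\to V_a$ with $\dot x=[x,\gamma]$ and $\dot y=[y,\gamma]$. The inclusion $M\to V_a$ then extends $D$-linearly to the self-extension, which gives a splitting over $K_a$.

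For $a=\infty$, put $\gamma=\sum_{j\ge0}x^{-j-1}\dot x\,x^j$. Since $\dot x$ has finite rank, this converges and has bounded image. It satisfies $[x,\gamma]=\dot x$. By the cocycle condition, $r=\dot y-[y,\gamma]$ commutes with $x$. Its image is a bounded $k[x]$-submodule of $V_\infty$, so $r=0$.

For finite $a$, choose a $k$-linear left inverse $\nu$ of $\xi=x-a$ on $M$, and put $\gamma=-\sum_{j\ge0}\xi^j\dot x\,\nu^{j+1}$. Again $[x,\gamma]=\dot x$. The map $r=\dot y-[y,\gamma]$ extends to an $O_a$-linear map $M_a\to M_a$ with bounded image, so it kills the maximal divisible submodule of $M_a$.

By §4, the quotient of $M_a$ by this submodule is $(W/\Theta W)[[z]]$, which has an $O_a$-basis $e_i$ killed by $y$. The same description shows that $y$ is surjective on $M_a$. Define an $O_a$-linear map $h$ on this quotient by choosing $h(e_i)\in M_a$ with $y\,h(e_i)=r(e_i)$. Then $r=[y,h]$, and $\gamma+h$ is the required map.

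**Localisation is surjective.** Let $\dot A=[y,g_a]$ represent a class in $\mathcal T_V$. Enlarge $S$ so that $\dot A$ preserves $V(U)$, and let $g=(g_a)$ act on $\mathbb V$. By (9) and the finiteness of coherent cohomology, there is a lattice $\Lambda\subset\mathbb V'$ with $\mathbb V=V(U)\oplus\Lambda$. Let $\pi$ now denote the projection onto $V(U)$ along $\Lambda$.

On $V(U)$, subtract the coboundary of $\pi g$ from the cocycle $(0,\dot A)$. The result is $([x,(1-\pi)g],[y,(1-\pi)g])$. Its values lie in $V(U)$, so we may apply $\pi$ to it and obtain
$$\dot x=\pi x(1-\pi)g,\qquad\dot y=\pi y(1-\pi)g.$$
These operators have finite rank, and their images lie in $V(U)\cap\mathbb V'=M$. They restrict to a cocycle on $M$ whose localisation is the given class.

**The forms agree.** Do the same for a second class $\dot A'$, with a common $S$. All images lie in $M$, so the trace in (5) can be taken on $V(U)$. By (15) we may then replace $(\dot x',\dot y')$ by $(0,\dot A')$. Since $x$ preserves $V(U)$, we have $\pi x(1-\pi)=[\pi,x]$. The trace becomes
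$$-\operatorname{Tr}(\dot x\dot A')=-c_\pi(x,g\dot A').$$
The operators $x$ and $g\dot A'$ commute, so by (6) this is independent of $\pi$. Evaluating it by (7) in $K_a$-bases of the $V_a$ gives $\sum_a\operatorname{Res}_a\operatorname{tr}(g_a\dot A')\,dx$. This proves (5).

Finally, the space $\mathcal T_M$ and the right side of (5) are unchanged by $(x,y)\mapsto(y,-x)$. ∎

## 7. Proof of Theorem C

We use the following standard facts about the Riemann–Hilbert–Birkhoff correspondence [BV, Ma, B3, BY]. Call a holomorphic family of connections $V_t$ *isoformal* if there are formal isomorphisms $V_{t,a}\cong V_{0,a}$ that are holomorphic in $t$. Such a family has holomorphic Stokes data and holomorphic sectorial solutions, whose asymptotic expansions can be differentiated in $t$. Locally, $\mathcal M$ carries such a family, and this identifies its tangent spaces with the spaces $\mathcal T_V$.

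**The transform is bijective.** The formal types of $V$ determine $\mathbb M$. By §4, this determines $\hat V_\infty$, hence the rank of $\hat V$, and all wild branches of $\hat V$. For a tame branch at a finite point, it then determines $\dim\hat W$ and the action of $\hat\Theta$ on $\hat W/\ker\hat\Theta$. These fix the conjugacy class of $\hat\Theta$. So the transform maps $\mathcal M$ to $\hat{\mathcal M}$, and the inverse transform maps back.

**It is holomorphic.** An isoformal family gives submodules $M_t$ of a fixed $\mathbb M$. Let $\Lambda\subset\mathbb M$ be a lattice with $M_0+\Lambda=\mathbb M$. For $t$ near $0$ and $j$ large, $M_t\cap\Lambda$ is the kernel of a surjective holomorphic map from $H^0(\mathcal E_t(jS))$ to a fixed finite-dimensional space. So these spaces form a holomorphic vector bundle.

In particular, the spaces $F_j=H^0(\hat{\mathcal E}_t(j\infty))$ form holomorphic bundles for large $j$. Consider the standard resolution
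$$0\to F_{j-1}\otimes\mathcal O(-1)\to F_j\otimes\mathcal O\to\hat{\mathcal E}_t(j\infty)\to0 .$$
Its first map is built from the inclusion and the action of $y$, and the connection is induced by $-x$. So $\hat V_t$ is a holomorphic family.

The map to $\mathbb M$ trivialises its branches holomorphically, except for tame branches at finite points. These split off holomorphically by the usual recursion. They are logarithmic, with non-resonant residue in a fixed conjugacy class, so they are also trivial locally in $t$. Thus $\hat V_t$ is isoformal and the transform is holomorphic.

The first-order jet of $M_t$ is a self-extension of $M$ that localises to the jets of $V_t$ and $\hat V_t$. So the differential of the transform is the isomorphism of Theorem B.

**Comparison of forms.** It remains to show that the Betti form $\Omega_B$ is a universal multiple of $\Omega$. We include the contour argument, in the style of [B1, BK], in order to cover all formal types.

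Stokes data satisfy a relation $\prod_aC_a^{-1}h_aS_{a,l}\cdots S_{a,1}C_a=1$, in which the formal monodromies $h_a$ can be held fixed. Write this word as $J_1\cdots J_r=1$ and put $P_j=J_1\cdots J_j$. Let $\mathbf d$ be the differential in the parameters, and put $(f|g)=\operatorname{tr}(f^{-1}\mathbf df\wedge\mathbf dg\,g^{-1})$. The form of [B3, BY] is
$$\Omega_B=-\tfrac12\sum_j(P_{j-1}|J_j).$$
Regrouping by the identity $(f|g)+(fg|h)=(g|h)+(f|gh)$ gives its usual expression as a sum of fission forms and fusion terms.

Choose a nonsingular base point $x_0$ and draw from it one loop around each pole. Inside each loop, join $x_0$ to the pole by one arc for each singular direction and one arc for the branch cut. Each face of this graph carries a fundamental solution $\Psi$, which inside the loops is the canonical sectorial solution. The jumps $\Psi_+=\Psi_-J$, read around $x_0$, are $J_1,\dots,J_r$.

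The form $\beta=\operatorname{tr}(\mathbf d\Psi\,\Psi^{-1}\wedge\mathbf dA)\,dx$ is holomorphic on each face. At a pole $a$, the matrix $\mathbf d\Psi\,\Psi^{-1}$ has asymptotic expansion $g_a$ in every sector. So the sum of the integrals of $\beta$ over shrinking circles around the poles tends to $4\pi i\,\Omega$. Across an edge, $\beta$ jumps by the $x$-differential of
$$\chi=\operatorname{tr}(\mathbf dJ\,J^{-1}\wedge\Psi_-^{-1}\mathbf d\Psi_-),$$
and $\chi$ changes sign when the two sides of the edge are exchanged. By Cauchy's theorem, $\pm4\pi i\,\Omega$ is the sum of the values of $\chi$ at the ends of the edges.

At a pole, $\chi$ decays exponentially along singular directions, and it vanishes on the cut because $\mathbf dh_a=0$. At $x_0$, the solutions in the successive corners are $\Psi_0P_{j-1}$. The terms containing $\mathbf d\Psi_0$ cancel, because
$$\sum_jP_{j-1}\,\mathbf dJ_j\,J_j^{-1}P_{j-1}^{-1}=\mathbf dP_r\,P_r^{-1}=0.$$
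What remains is $-\sum_j(P_{j-1}|J_j)=2\Omega_B$. Hence $\Omega_B=\pm2\pi i\,\Omega$, with a sign that depends only on orientation conventions. Theorem C now follows from Theorem B. ∎

## 8. Examples

**Harnad duality.** Suppose all branches are tame, as for $A=A_\infty+\sum_iA_i/(x-a_i)$ with $A_\infty$ semisimple. Then Theorem A gives $\tau=\hat\tau$.

**p–q duality.** The $(p,q)$ model has a single branch, with $(m,n)=(-p,-q)$, $W=k$ and $\Theta=0$. Here $M\subset k((z))$ is the Kac–Schwarz point of the Sato Grassmannian, and (2) is the logarithmic derivative of its KP tau function [SW]. For all coprime $p,q$ and every solution of the string equation, Theorem A gives
$$\tau_{p,q}(t)=\tau_{q,p}(\hat t)\cdot t_{p+q}^{-(pq-1)/(24q)}\exp\Big(\tfrac12\operatorname{Res}\hat T\,d\phi\Big),$$
where $\hat t$ denotes the coefficients of $\hat T$.

For $(p,q)=(2,3)$ and $T=t_5z^{-5}+t_3z^{-3}+t_1z^{-1}$, expanding (3) gives, up to a constant,
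$$\log\frac{\tau_{2,3}}{\tau_{3,2}}=-\frac{t_1^2t_3}{10\,t_5}+\frac{t_1t_3^3}{25\,t_5^2}-\frac{3\,t_3^5}{625\,t_5^3}-\frac5{72}\log t_5 .$$
This agrees with the formula of [FKN], as quoted in [L], at vanishing even times. Their logarithmic terms are $-\frac1{40}\log t_5+\frac1{15}\log\hat t_5$, and $\hat t_5$ is proportional to $t_5^{-2/3}$.
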